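\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The tautological ring above degree $2g/3$]{The tautological ring of $\mathcal M_{g,n}$ in degrees above $2g/3$ via the $3$-spin relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tautological groups $R^d(\M_{g,n})$ for all $n\geq 0$ and all $d>2g/3$. We give a basis of the dual space in terms of $\lambda_g\lambda_{g-1}$-integrals and a closed formula for the dimension. In these degrees the $3$-spin relations of Pandharipande, Pixton, and Zvonkine are complete, and the generalized perfect pairing conjecture of Buryak, Shadrin, and Zvonkine holds. In particular, Faber's pairing $R^k(\M_g)\times R^{g-2-k}(\M_g)\to\Q$ is perfect for $g\geq 3k+4$. For $n\geq 1$ our description of the dual space fails when $d\leq(2g-4)/3$, so the constant $2/3$ is optimal.
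\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The tautological ring $R^*(\M_{g,n})$, $g\geq2$, first studied by Mumford~\cite{Mum83} and Faber~\cite{Fab99}, is the subring of the rational Chow ring generated by the $\psi$- and $\kappa$-classes. Its top degree is well understood. The ring vanishes in degrees $d\geq g$~\cite{Loo95,Ion02}, and we have $\dim R^{g-1}(\M_{g,n})=n$ and $\dim R^{g-2}(\M_g)=1$~\cite{Loo95,Fab97,BSZ16}. Kramer, Labib, Lewanski, and Shadrin~\cite{KLLS} derived the vanishing and the upper bounds from the $r$-spin relations. They also bounded the dimensions in lower degrees, extending \cite[theorem 6]{PPZ19}. Already one step below the top degree, these bounds grow with $g$. For instance, they give $\dim R^{g-3}(\M_g)\leq 1+\lfloor (g-3)/2\rfloor$, while the expected dimension is~$1$.

The expected dimensions come from Faber's conjecture that the pairing between $R^k(\M_g)$ and $R^{g-2-k}(\M_g)$ is perfect. Its generalization to $n\geq1$ in~\cite{BSZ16} says that a class in $R^d(\M_{g,n})$, $d\leq g-1$, vanishes if its products with all classes of degree $g-1-d$ vanish. Faber checked his conjecture for $g\leq23$, but Pixton~\cite{Pix26} recently disproved it in $R^{12}(\M_{25})$. This leaves the question in which degrees these conjectures are true.

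We prove that they are true for all $n$ and all $d>2g/3$, and that in this range
\begin{equation}\label{eq:dim}
\dim R^d(\M_{g,n})=[q^{g-1-d}]\ \frac{n-(n-1)q}{(1-q)^n}\prod_{m\geq1}\frac1{1-q^m}.
\end{equation}
For $d=g-1$ this is the known value $n$. The next case is $\dim R^{g-2}(\M_{g,n})=n^2+1$ for $g\geq7$. For $\M_g$ we obtain that $\dim R^{g-2-k}(\M_g)$ is the number $p(k)$ of partitions of $k$ whenever $g\geq3k+4$. All of this follows from theorem~\ref{thm:main}, which gives a basis of the dual space of $R^d(\M_{g,n})$. For $n\geq1$ the range of that theorem is optimal up to at most two values of $d$, which we do not decide. For the perfect pairing property alone, the constant $2/3$ is optimal if the Faber-Zagier relations are complete.

We use the $3$-spin relations of Pandharipande-Pixton-Zvonkine~\cite{PPZ15}, which hold in the Chow ring by the work of Janda~\cite{Jan17}, and we look for all linear forms that annihilate them. It helps to allow linear forms that are not homogeneous. This larger problem is an interpolation problem for symmetric polynomials, and its solutions turn out to be trigonometric residues. We then find the homogeneous ones.

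Two of our tools come from earlier work. Choosing the primary fields so that a system of relations becomes triangular is the method of~\cite{KLLS}. The two $3$-spin series are known to become sines after their coefficients are divided by double factorials, see~\cite{BJP15}. The compatibility of the Faber-Zagier relations with the $\lambda_g\lambda_{g-1}$-integrals, proved by Faber and Zagier and by Pixton~\cite{Pix13}, is a special case of our lemma~\ref{lem:trig}. Our main result can be seen as a converse to that compatibility.

\subsection{Organization of the paper}
Section~\ref{sec:rel} turns the $3$-spin relations into an interpolation problem, and section~\ref{sec:bound} bounds the dimension of its solution space. Section~\ref{sec:main} contains the main theorem and its proof, apart from a non-degeneracy statement that is proved in section~\ref{sec:nondeg}. In section~\ref{sec:low} we discuss the optimality of the range.

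\section{The \texorpdfstring{$3$}{3}-spin relations}\label{sec:rel}

In this section we state the relations and dualize them. Throughout the paper $g\geq2$, $n\geq0$, $d\geq0$, and
\[
\chi=2g-2+n,\qquad \delta=g-d,\qquad w=3d-g-1=2d-1-\delta .
\]
We write $(a)_m=\Gamma(a+m)/\Gamma(a)$. Let $S=\bigoplus_D S_D$ be the graded polynomial ring $\Q[\psi_1,\dots,\psi_n,\kappa_1,\kappa_2,\dots]$. Its elements define classes on $\oM_{g,n}$, with $\kappa_m=\pi_*\psi_{n+1}^{m+1}$, and it surjects onto $R^*(\M_{g,n})$.

\subsection{Definition}
For power series $f=\sum_a f_az^a$ with $f_0\neq0$ and $h_i=\sum_a h_{i,a}z^a$, $i=1,\dots,n$, we put
\[
\Omega(f;h_1,\dots,h_n)=f_0^{-\chi}\exp\Big(-\sum_{m\geq1}\kappa_m\,[z^m]\log\frac f{f_0}\Big)\prod_{i=1}^nh_i(\psi_i).
\]
Let $\pi^{(l)}\colon\oM_{g,n+l}\to\oM_{g,n}$ be the forgetful map. The standard expression of multi-index $\kappa$-classes as sums over permutations, with $\kappa_0=\chi$, gives the identity
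\begin{equation}\label{eq:push}
\Omega(f;h_1,\dots,h_n)=\sum_{l\geq0}\frac1{l!}\,\pi^{(l)}_*\Big(\prod_{i=1}^nh_i(\psi_i)\prod_{i=n+1}^{n+l}\psi_i\big(1-f(\psi_i)\big)\Big)
\end{equation}
on $\oM_{g,n}$, as power series in $f_0-1$. Define
\[
K_j(z)=\sum_{m\geq0}\frac{(\frac12+\frac j3)_m(\frac12-\frac j3)_m}{m!}\,z^m .
\]
The coefficient of $z^m$ is a polynomial of degree exactly $m$ in $j^2$. The series $\boldsymbol B_0$ and $\boldsymbol B_1$ of~\cite{PPZ15} are $K_1(-432z)$ and $K_2(-432z)$.

We need the following part of \cite[theorem 1]{PPZ15} and~\cite{Jan17}. \emph{If $a_1,\dots,a_n\in\{0,1\}$ and $3D-g-1-\sum a_i$ is a non-negative even integer, then the degree $D$ part of $\Omega(K_1;K_{1+a_1},\dots,K_{1+a_n})$ on $\oM_{g,n}$ is a sum of classes pushed forward from the boundary divisors.}

\subsection{Large primary fields}
We think of $j-1$ as a primary field, and we allow it to be larger than $1$. For $l\geq0$ put
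\[
\Omega[j_1,\dots,j_{n+l}]=\frac{\partial^l}{\partial t_1\cdots\partial t_l}\bigg|_{t=0}\Omega\Big(K_1+\sum_{a=1}^lt_aK_{j_{n+a}};K_{j_1},\dots,K_{j_n}\Big).
\]
We call $(j_1,\dots,j_{n+l})$ \emph{admissible} if the $j_i$ are positive integers prime to $3$ and $w-\sum_i(j_i-1)$ is a non-negative even integer.

\begin{lemma}\label{lem:rel}
For every admissible sequence, the degree $d$ part of $\Omega[j_1,\dots,j_{n+l}]$ vanishes in $R^d(\M_{g,n})$.
\end{lemma}

\begin{proof}
Comparing coefficients gives $K_{-j}=K_j$ and $K_{j+3}=K_{j-3}-\frac{4j}3zK_j$. By induction, if $j>0$ is prime to $3$, then $K_j$ is a linear combination of series $z^eK_{1+a}$ with $e\geq0$, $a\in\{0,1\}$, and $j-1-3e-a$ non-negative and even. By multilinearity we may therefore replace each $K_{j_i}$ by $z^{e_i}K_{1+a_i}$, where $w-\sum(3e_i+a_i)$ is non-negative and even.

Take the relation on $\oM_{g,n+l}$ of degree $D=d-\sum e_i$ with primary fields $a_i$. Multiply it by $\prod_i\psi_i^{e_i}\prod_{i>n}\psi_i$, push it forward, and restrict it to $\M_{g,n}$. By~\eqref{eq:push}, the main term gives the required class up to sign. A boundary divisor can contribute only if it parametrizes curves with a rational tail that carries $t\geq1$ forgotten points and at most one other marked point. The moduli space of such tails has dimension less than $t$, so $\prod_{i>n}\psi_i$ vanishes on this divisor.
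\end{proof}

For $n=0$ these relations span the Faber-Zagier relations of~\cite{PP}, since the change from the $K_j$ to the $z^eK_{1+a}$ is triangular.

\subsection{Solutions of the relations}
To a linear form $\Phi$ on $S$ that vanishes in large degrees we associate the function
\[
F_\Phi(f;h_1,\dots,h_n)=\Phi\big(\Omega(f;h_1,\dots,h_n)\big).
\]
Give $f_a/f_0$ and $h_{i,a}$ degree $a$. The coefficients of $\log(f/f_0)$ freely generate the ring $\Q[f_1/f_0,f_2/f_0,\dots]$. Hence $\Phi\mapsto F_\Phi$ identifies $S_D^*$ with the space of functions that are linear in each $h_i$ and equal to $f_0^{-\chi}$ times a homogeneous polynomial of degree $D$ in these variables. We use this identification from now on.

For $\Phi\in(S_{\leq d})^*$ define
\[
T_\Phi(j_1,\dots,j_{n+l})=\frac{(-1)^l}{(\chi)_l}\,\Phi\big(\Omega[j_1,\dots,j_{n+l}]\big).
\]
These functions have the following properties.
\begin{enumerate}
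\item[(T1)] $T_\Phi$ is a polynomial of total degree at most $d$ in the $j_i^2$, and it is symmetric in the last $l$ arguments.
\item[(T2)] $T_\Phi(j_1,\dots,j_{n+l},1)=T_\Phi(j_1,\dots,j_{n+l})$. This is Euler's identity, since an $l$-th derivative of $F_\Phi$ scales with exponent $-\chi-l$ under rescaling of $f$.
\item[(T3)] The values of $T_\Phi$ at positive integers prime to $3$ determine $\Phi$. Indeed, the corresponding $K_j$ span $\Q[z]/(z^{d+1})$, so these values determine the Taylor series of $F_\Phi$ at $f=K_1$.
\end{enumerate}

Let $\Sol\subset(S_{\leq d})^*$ be the space of all $\Phi$ such that $T_\Phi$ vanishes at every admissible sequence. By lemma~\ref{lem:rel},
\begin{equation}\label{eq:incl}
R^d(\M_{g,n})^*\subset\Sol\cap S_d^* .
\end{equation}
Note that a homogeneous component of an element of $\Sol$ need not lie in $\Sol$.

\section{Dimensional bound for \texorpdfstring{$R^d(\M_{g,n})$}{the tautological groups}}\label{sec:bound}

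In this section we bound $\dim\Sol$ in terms of $n$ and $\delta$ only. There is no restriction on $d$ here.

A \emph{type} is a sequence of integers $I=(b_1,\dots,b_{n+r})$, $r\geq0$, with $b_i\geq0$ for $i\leq n$ and $b_i\geq2$ for $i>n$. The last $r$ entries are unordered. Its \emph{size} and \emph{cost} are
\[
|I|=\sum_ib_i,\qquad c(I)=\sum_i\lceil b_i/2\rceil .
\]

\begin{proposition}\label{prop:bound}
We have
\[
\dim R^d(\M_{g,n})\leq\dim\Sol\leq\sum_{I\,:\,c(I)\leq\delta}\Big(\Big\lfloor\frac{\delta-c(I)}2\Big\rfloor+1\Big).
\]
\end{proposition}

\begin{proof}
Let $X_0,X_1,X_2,\ldots=1,2,4,5,7,\dots$ be the positive integers prime to $3$, so that $X_b-1=2b-\lceil b/2\rceil$. For $\Phi\in\Sol$, a type $I$, and an integer $N\geq0$, put
\[
T_I(N)=T_\Phi(X_{b_1},\dots,X_{b_{n+r}},\underbrace{2,\dots,2}_N).
\]
By (T2) and (T3), the functions $T_I$ determine $\Phi$. Let $\Sol_k$ be the subspace on which $T_{I}=0$ for all $|I|<k$.

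Let $\Phi\in\Sol_k$ and $|I|=k$. We claim that $T_I$ is a polynomial in $N$ of degree at most $d-k$. For each $i\leq n+r$, apply to $T_\Phi$ the divided difference in the variable $j_i^2$ with nodes $X_0^2,\dots,X_{b_i}^2$. The result $U$ is a symmetric polynomial of degree at most $d-k$ in the squares of the remaining arguments, and it satisfies (T2). Its value $U(2^N)$ at $N$ arguments equal to $2$ is a linear combination of $T_I(N)$ and of values of $T_\Phi$ in which some of the $b_i$ are lowered. By (T2), the latter have the form $T_{I'}(N')$ with $|I'|<k$, so they vanish. Thus $U(2^N)$ equals $T_I(N)$ times a non-zero constant that does not depend on $N$.

If $k>d$, then $U=0$. Otherwise, by (T2), the forward difference of order $d-k+1$ of $N\mapsto U(2^N)$ is obtained by taking the difference between the values $2$ and $1$ in $d-k+1$ distinct arguments of $U$. This gives zero, because every monomial of $U$ misses one of these arguments. The claim follows, and in particular $\Sol_{d+1}=0$.

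Next, $T_I(N)=0$ whenever $N\geq0$ and the number
\[
w-\sum_i(X_{b_i}-1)-N=2(d-k)-1-(\delta-c(I))-N
\]
is non-negative and even. There are at least $d-k-\lfloor(\delta-c(I))/2\rfloor$ such values of $N$. Therefore $T_I=0$ if $c(I)>\delta$, and otherwise $T_I$ lies in a fixed space of dimension at most $\lfloor(\delta-c(I))/2\rfloor+1$. The map $\Phi\mapsto(T_I)_{|I|=k}$ is injective on $\Sol_k/\Sol_{k+1}$. Summing over $k$ and using~\eqref{eq:incl} proves the proposition.
\end{proof}

\section{The dimension of \texorpdfstring{$R^{>2g/3}(\M_{g,n})$}{the groups above degree 2g/3}}\label{sec:main}

Let $J\subset S$ be the ideal spanned by the monomials in which at most one of $\psi_1,\dots,\psi_n$ has exponent zero. Thus $J=S$ for $n\leq1$. For $\beta\in J$, the class $\beta\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\oM_{g,n}$, see \cite[proposition 2.1]{BSZ16} and~\cite{Fab97}. Hence the linear form
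\[
\Phi_\beta(\alpha)=\int_{\oM_{g,n}}\alpha\,\beta\,\lambda_g\lambda_{g-1},\qquad\alpha\in S,
\]
factors through $R^*(\M_{g,n})$, and even through its image in $H^*(\M_{g,n};\Q)$. In this section we prove the following theorem.

\begin{theorem}\label{thm:main}
Let $g\geq2$, $n\geq0$, and $d>2g/3$. Then the map
\begin{equation}\label{eq:map}
J_{g-2+n-d}\longrightarrow R^d(\M_{g,n})^*,\qquad\beta\longmapsto\Phi_\beta,
\end{equation}
is an isomorphism, and the relations of lemma~\ref{lem:rel} span the kernel of $S_d\to R^d(\M_{g,n})$.
\end{theorem}

We first record its consequences.

\begin{corollary}
For $d>2g/3$, the dimension of $R^d(\M_{g,n})$ is given by~\eqref{eq:dim}, and $R^d(\M_{g,n})$ injects into $H^{2d}(\M_{g,n};\Q)$. If $n\geq1$, every non-zero class in $R^d(\M_{g,n})$ has a non-zero product with some class in $R^{g-1-d}(\M_{g,n})$.
\end{corollary}

\begin{proof}
The Hilbert series of $J$ is $q^{n-1}$ times the series in~\eqref{eq:dim}. The forms $\Phi_\beta$ separate the elements of $R^d(\M_{g,n})$ and factor through cohomology. For $n\geq1$, each monomial $\beta\in J$ has the form $\beta'\beta_s$ with $\beta_s=\prod_{i\neq s}\psi_i$, and $\Phi_\beta(\alpha)=\Phi_{\beta_s}(\alpha\beta')$.
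\end{proof}

\begin{corollary}
For $k\geq0$ and $g\geq3k+4$, the pairing $R^k(\M_g)\times R^{g-2-k}(\M_g)\to R^{g-2}(\M_g)\cong\Q$ is perfect, and both groups have dimension $p(k)$.
\end{corollary}

\begin{proof}
Apply the theorem with $n=1$ and $d=g-1-k$. It shows that $R^k(\M_{g,1})=S_k$ and that the pairing of this group with $R^{g-1-k}(\M_{g,1})$ is perfect. The map $\pi\colon\M_{g,1}\to\M_g$ is proper, $\pi_*$ preserves tautological classes, and $\pi_*(\psi_1\pi^*\alpha)=(2g-2)\alpha$.

Let $\alpha$ lie in the kernel of the pairing on $\M_g$. By the projection formula, $\pi^*\alpha=0$ if $\deg\alpha=k$, and $\psi_1\pi^*\alpha=0$ if $\deg\alpha=g-2-k$. In both cases $\alpha=0$. Finally, the elements $\pi^*\kappa_m=\kappa_m-\psi_1^m$ are algebraically independent in $S$, so $\dim R^k(\M_g)=p(k)$.
\end{proof}

\begin{remark}
Together with Faber's computations for $g\leq23$, this shows that the pairing is perfect for $k\leq6$ in every genus. In particular, $\dim R^{g-3}(\M_g)=1$ for all $g\geq3$.
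\end{remark}

\subsection{Residue functionals}
Let $\mathcal B$ be the linear map $z^a\mapsto x^{a+1/2}/(\frac32)_a$. We use the new variables
\[
\eta=\mathcal Bf=x^{1/2}u,\qquad \xi_i=\mathcal Bh_i=x^{1/2}v_i,\quad i=1,\dots,n,
\]
and we put $\xi_i=\eta$ and $v_i=u$ for $i>n$. For $m\in\mathbb Z$ define the powers of $\partial=d/dx$ by
\[
\partial^mx^{a+1/2}=e_m(a)\,x^{a+1/2-m},\qquad e_m(a)=\frac{\Gamma(a+\frac32)}{\Gamma(a+\frac32-m)}.
\]
Thus $\partial^{-1}=\int_0^x$, and $\mathcal B$ turns multiplication by $z$ into $\partial^{-1}$. We let any function $e(a)$ act on power series by $x^a\mapsto e(a)x^a$.

A \emph{word} is a sequence of integers $W=(m_1,\dots,m_{n+r})$, $r\geq0$, whose last $r$ entries are non-zero and unordered. It is \emph{reduced} if none of the last $r$ entries equals $1$. Let $M$ be the sum of its positive entries and $-L$ the sum of its negative entries. Its \emph{cost} is $c(W)=M+L$. Replacing each entry $m>0$ by $2m-1$ and each entry $m\leq0$ by $-2m$ gives a cost-preserving bijection from reduced words to types.

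For a word $W$ and an integer $D$ we put
\begin{align*}
[W]&=\eta^{-\chi-r}\prod_{i=1}^{n+r}\partial^{m_i}\xi_i,\\
\langle W\rangle_D&=\Res_{x=0}\,x^{g-2+M-L-D}\,[W]\,dx=[x^D]\ u^{-\chi-r}\prod_{i=1}^{n+r}e_{m_i}v_i .
\end{align*}
A zero among the last $r$ entries would not change $[W]$, so we delete such zeros when they arise. The last expression shows that $\langle W\rangle_D\in S_D^*$. Let $V^D_c$ be the span of the $\langle W\rangle_D$ over all words with $c(W)\leq c$.

\begin{proposition}\label{prop:nondeg}
If $D\geq2c$, the functionals $\langle W\rangle_D$ with $W$ reduced and $c(W)\leq c$ form a basis of $V^D_c$.
\end{proposition}

The proof is given in section~\ref{sec:nondeg}.

\subsection{Hodge integrals as residues}
We call a reduced word a \emph{Faber word} if $(M,L)=(1,\delta-1)$ or $(M,L)=(0,\delta-2)$. For such a word, $\langle W\rangle_d=\Res\,[W]\,dx$. The assignment
\[
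W\longmapsto\beta_W=\prod_{i\leq n}\psi_i^{1-m_i}\prod_{i>n}\kappa_{-m_i}
\]
is a bijection from the Faber words to the monomials in $J_{g-2+n-d}$.

\begin{lemma}\label{lem:hodge}
For a Faber word $W$, the form $\Phi_{\beta_W}$ is a non-zero multiple of $\langle W\rangle_d$ plus a linear combination of the $\langle W'\rangle_d$ for shorter Faber words $W'$.
\end{lemma}

\begin{proof}
We argue by induction on $r$, for all $d$ at once. Faber's intersection formula~\cite{LX09,BS11}, in the form of \cite[lemma 2.2]{BSZ16}, says that
\[
\int_{\oM_{g,N}}\lambda_g\lambda_{g-1}\prod_{i=1}^N\psi_i^{a_i+1}=C_g\,\frac{(2g-3+N)!}{\prod_i(\frac32)_{a_i}}
\]
if $\sum a_i=g-2$, all $a_i\geq-1$, and at most one $a_i$ equals $-1$. The constant $C_g$ is non-zero by~\cite{Fab97}.

Let $r=0$. By scaling we may assume $f_0=1$. Substituting the formula in~\eqref{eq:push} and using $e_m(a)/(\frac32)_a=1/(\frac32)_{a-m}$, we obtain
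\[
F_{\Phi_{\beta_W}}=C_g\,[x^d]\sum_{l\geq0}\frac{(\chi+l-1)!}{l!}(1-u)^l\prod_{i=1}^ne_{m_i}v_i=C_g\,(\chi-1)!\,\langle W\rangle_d .
\]

By the definition of $\Omega$, multiplication of $\beta$ by $\kappa_m$ acts on $F_{\Phi_\beta}$ as the derivative with respect to $f$ in the direction $-z^mf$. In terms of $\eta$, this is the direction $-\partial^{-m}\eta$. The derivative of $[W]$ is $(\chi+r)[W,-m]$ minus the $r$ terms in which one of the last $r$ entries of $W$ is lowered by $m$. This gives the induction step.
\end{proof}

\subsection{Trigonometric solutions}
We now construct elements of $\Sol$. Substitute $x^{1/2}=\sin\frac{3\theta}2$ and put $y=\cos\theta$. Then
\begin{equation}\label{eq:xy}
x=\tfrac12(1-y)(2y+1)^2,\qquad\frac{dx}{d\theta}=\tfrac32\sin3\theta=\tfrac32(4y^2-1)\sin\theta .
\end{equation}
The classical identity $\sin a\tau=a\sin\tau\cdot{}_2F_1\big(\frac{1+a}2,\frac{1-a}2;\frac32;\sin^2\tau\big)$ gives
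\[
\mathcal BK_j=\frac3{2j}\sin j\theta .
\]
Define operators on odd power series in $\theta$ by
\[
E_m=(\sin\theta)^m\frac{d^m}{d\theta^m}\quad(m\geq0),\qquad E_m=(\sin\theta)^{2m}\,\partial^m\quad(m<0).
\]
They do not lower the order of vanishing at $\theta=0$.

For a reduced word $W$ with $c(W)\leq\delta$, let $Q_W$ be the space of polynomials $P(y)$ of degree at most $\delta-c(W)$ with $P(-y)=(-1)^{\delta-c(W)}P(y)$. For $P\in Q_W$ put
\[
G_W(P)=\Res_{\theta=0}\ P(y)\,(\sin\theta)^{2\delta-3}\,\eta^{-\chi-r}\prod_{i=1}^{n+r}E_{m_i}\xi_i\ d\theta .
\]

\begin{lemma}\label{lem:trig}
We have $G_W(P)\in\Sol$.
\end{lemma}

\begin{proof}
The degree $D$ part of the integrand has order at least $(2\delta-3)+(2-2g)+2D=2D-2d-1$ in $\theta$. Hence $G_W(P)\in(S_{\leq d})^*$.

Let $(j_1,\dots,j_{n+l})$ be admissible and put $s=\sum(j_i-1)$. By the Leibniz rule, the corresponding value of $T_{G_W(P)}$ is a linear combination of residues at $\theta=0$ of functions
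\[
H(\theta)=\frac{P(\cos\theta)}{(\sin\theta)^{2d+1}}\prod_{(m,j)}\frac{E_m\sin j\theta}{\sin\theta}.
\]
Here every $j$ is positive and prime to $3$, the sum of the $|m|$ is $c(W)$, and the sum of the $j-1$ is $s$.

If $j$ is prime to $3$, then
\[
\partial^{-1}\sin j\theta=\frac34\Big(\frac{\sin(j-3)\theta}{j-3}-\frac{\sin(j+3)\theta}{j+3}\Big),
\]
and $j\pm3$ are again prime to $3$. It follows that, for every $m\in\mathbb Z$, the function $(E_m\sin j\theta)/\sin\theta$ is meromorphic with poles only in $\pi\mathbb Z$. It is $O\big(\exp((j-1+|m|)\,|\mathrm{Im}\,\theta|)\big)$ as $|\mathrm{Im}\,\theta|\to\infty$, and the shift $\theta\mapsto\theta+\pi$ multiplies it by $(-1)^{j-1+m}$.

Consequently $H$ grows with exponent at most $\delta+s-2d-1=s-w-2<0$, and the shift multiplies it by $(-1)^{s-w}=1$. Integration over the boundary of the strip $|\mathrm{Re}\,\theta|\leq\pi/2$ shows that the residue of $H$ at $0$ vanishes.
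\end{proof}

Note that the dimension of $\bigoplus_WQ_W$ is exactly the upper bound in proposition~\ref{prop:bound}.

\subsection{Reduction to Faber words}
To decide which combinations of the $G_W(P)$ are homogeneous, we compute their components modulo words of smaller cost. For a reduced word $W$ and $P\in Q_W$, put
\begin{gather*}
k=\delta-c(W),\qquad \varepsilon=\delta-2+M-L=k+2M-2,\\
B_{W,P}=P(y)\,(1+y)^{\varepsilon}(2y-1)^{M-1}(2y+1)^{M-1-2\varepsilon}.
\end{gather*}
By~\eqref{eq:xy}, $x$ is a local parameter at $y=1$, so we can view $B_{W,P}$ as a power series in~$x$.

\begin{lemma}\label{lem:comp}
There is a constant $\gamma_W\neq0$ such that, for all $i\geq0$, the component of $G_W(P)$ of degree $d-i$ is congruent to
\[
\gamma_W\big([x^i]B_{W,P}\big)\,\langle W\rangle_{d-i}\quad\text{modulo }V^{d-i}_{c(W)-1}.
\]
If $M\leq1$, this congruence is an equality.
\end{lemma}

\begin{proof}
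For $m\geq1$, the operator $E_m$ equals $(\sin\theta\,\frac{dx}{d\theta})^m\partial^m$ plus a combination of $\partial,\dots,\partial^{m-1}$. The coefficients are even in $\theta$, hence power series in $x$. These additional terms give words of smaller cost, and they are absent if $M\leq1$.

By~\eqref{eq:xy}, the remaining term of $G_W(P)$ is a non-zero constant times
\[
\Res_{x=0}\,P(y)(1-y^2)^\varepsilon(4y^2-1)^{M-1}\,[W]\,dx=2^\varepsilon\Res_{x=0}\,x^\varepsilon B_{W,P}\,[W]\,dx .
\]
It remains to note that $\Res x^{\varepsilon+i}[W]\,dx=\langle W\rangle_{d-i}$.
\end{proof}

\begin{lemma}\label{lem:pade}
Suppose that $P\neq0$ and $[x^i]B_{W,P}=0$ for $1\leq i\leq2k+1$. Then $W$ is a Faber word and $B_{W,P}$ is a non-zero constant.
\end{lemma}

\begin{proof}
Write $B=B_{W,P}$ as a function of $y$. By assumption, $B=B(1)+O((y-1)^{2k+2})$. We have $B(1)\neq0$, since otherwise $P$ would vanish at $y=1$ to an order larger than its degree. So the logarithmic derivative
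\[
\frac{B'}B=\frac{P'}P+\frac\varepsilon{1+y}+\frac{2(M-1)}{2y-1}+\frac{2(M-1-2\varepsilon)}{2y+1}
\]
vanishes at $y=1$ to order at least $2k+1$.

If $k\leq1$, then $P$ is a multiple of $y^k$, and the value of $B'/B$ at $y=1$ is $\frac k6+M-1$. This forces $k=0$ and $M=1$. Then $L=\delta-1$, $\varepsilon=0$, and $B=P$ is constant.

Let $k\geq2$. The numerator of $B'/B$ over the common denominator $P(y)(1+y)(4y^2-1)$ has degree at most $k+2\leq2k$. Hence it is zero, and $B$ is constant. Considering the order of $B$ at $y=-1$, we find $\varepsilon\leq0$. Since $\varepsilon=k+2M-2$, this forces $k=2$ and $M=0$, so $L=\delta-2$.
\end{proof}

\begin{proposition}\label{prop:homog}
If $d>2g/3$, then $\Sol\cap S_d^*$ is contained in the span of the $\langle W\rangle_d$, where $W$ runs over the Faber words.
\end{proposition}

\begin{proof}
The assumption means that $d\geq2\delta+1$. If $\delta<0$, then $\Sol=0$ by proposition~\ref{prop:bound}, so let $\delta\geq0$. Consider the map
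\[
G\colon\bigoplus_WQ_W\to\Sol,\qquad \mathbf P=(P_W)\mapsto\sum_WG_W(P_W),
\]
where $W$ runs over the reduced words of cost at most $\delta$.

Suppose that $\mathbf P\neq0$ and $G(\mathbf P)\in S_d^*$. Let $c$ be the largest cost of a word with $P_W\neq0$, and put $k=\delta-c$. By lemma~\ref{lem:comp}, the component of $G(\mathbf P)$ of degree $d-i$ is congruent to
\begin{equation}\label{eq:top}
\sum_{c(W)=c}\gamma_W\big([x^i]B_{W,P_W}\big)\langle W\rangle_{d-i}\quad\text{modulo }V_{c-1}^{d-i}.
\end{equation}
For $0\leq i\leq2k+1$ we have $d-i\geq2c$. By proposition~\ref{prop:nondeg}, the functionals in~\eqref{eq:top} are then linearly independent modulo $V_{c-1}^{d-i}$. The components with $i\geq1$ vanish, so lemma~\ref{lem:pade} applies to every $W$ of cost $c$ with $P_W\neq0$. Each such $W$ is a Faber word, and $B_{W,P_W}$ is a non-zero constant. By the last statement of lemma~\ref{lem:comp}, $G_W(P_W)$ is a non-zero multiple of $\langle W\rangle_d$.

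Taking $i=0$ in~\eqref{eq:top}, we see that $G(\mathbf P)\neq0$. Thus $G$ is injective. By proposition~\ref{prop:bound}, it is therefore bijective.

Hence every non-zero element of $\Sol\cap S_d^*$ has the form $G(\mathbf P)$ considered above. Its terms of maximal cost are multiples of $\langle W\rangle_d$ for Faber words $W$. Removing them leaves an element of $\Sol\cap S_d^*$ with a smaller maximal cost, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By~\eqref{eq:incl}, proposition~\ref{prop:homog}, and lemma~\ref{lem:hodge}, we have
\[
R^d(\M_{g,n})^*\subset\Sol\cap S_d^*\subset\{\Phi_\beta\mid\beta\in J_{g-2+n-d}\}\subset R^d(\M_{g,n})^* .
\]
So all these spaces coincide, and~\eqref{eq:map} is surjective. The space $\Sol\cap S_d^*$ is the annihilator of the relations of lemma~\ref{lem:rel}, so these relations are complete. Finally, Faber words have cost at most $\delta$, and $d\geq2\delta$. By proposition~\ref{prop:nondeg} and lemma~\ref{lem:hodge}, the forms $\Phi_{\beta_W}$ are linearly independent. Hence~\eqref{eq:map} is injective.
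\end{proof}

\section{Non-degeneracy of the residue functionals}\label{sec:nondeg}

In this section we prove proposition~\ref{prop:nondeg}. Reduced words and types of a given cost are equal in number, so the proposition follows from the next two lemmata.

\begin{lemma}
The space $V_c^D$ is spanned by the $\langle W\rangle_D$ with $W$ reduced and $c(W)\leq c$.
\end{lemma}

\begin{proof}
If $W$ is not reduced, write $[W]=\eta^{-\chi-r}\,\partial\eta\cdot Y$, where $Y$ is the product of the other factors. Integration by parts gives
\[
\Res\,x^p\,[W]\,dx=\frac1{\chi+r-1}\Res\,\eta^{1-\chi-r}\,\partial(x^pY)\,dx .
\]
This expresses $\langle W\rangle_D$ through functionals $\langle W'\rangle_D$, where $W'$ is obtained from $W$ by deleting an entry $1$ and raising at most one other entry by $1$. Thus $c(W')\leq c(W)$. No new entry $1$ appears after position $n$, because the entries there are non-zero. We conclude by induction on the number of entries $1$ after position $n$.
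\end{proof}

\begin{lemma}
If $D\geq2c$, then $\dim V_c^D$ is at least the number of types of cost at most $c$.
\end{lemma}

\begin{proof}
For $b\geq0$ define
\[
\omega_b(a)=\frac{a(a-1)\cdots(a-b+1)}{(a+\frac32)_{\lfloor b/2\rfloor}} .
\]
For $l\geq0$ and $m\geq-l$, the function $(a+\frac32)_l\,e_m(a)$ is a polynomial of degree exactly $m+l$. Hence $\omega_b$ is a linear combination of the $e_m$ with $-\lfloor b/2\rfloor\leq m\leq\lceil b/2\rceil$. For a type $I=(b_1,\dots,b_{n+r})$ of cost at most $c$, it follows that
\[
\Theta_I=[x^D]\ u^{-\chi-r}\prod_{i=1}^{n+r}\omega_{b_i}v_i
\]
lies in $V_c^D$. We show that the $\Theta_I$ are linearly independent.

Let $I'=(b'_1,\dots,b'_{n+r'})$ be another type of cost at most $c$. Then $|I'|\leq2c\leq D$. Substitute
\[
v_i=x^{b_i'}\quad(i\leq n),\qquad u=1+tx+\sum_{j=n+1}^{n+r'}t_jx^{b'_j}
\]
in $\Theta_I$, and let $A_{I,I'}$ be the coefficient of $t^{D-|I'|}\prod_jt_j$.

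The function $\omega_b$ vanishes at $0,\dots,b-1$, and $\omega_b(b)\neq0$. For $i>n$ we have $b_i\geq2$, so $\omega_{b_i}u=\sum_jt_j\,\omega_{b_i}(b'_j)\,x^{b'_j}$. Therefore $A_{I,I'}=0$ unless there is an injection $\sigma\colon\{1,\dots,n+r\}\to\{1,\dots,n+r'\}$ that fixes $1,\dots,n$ and satisfies $b_i\leq b'_{\sigma(i)}$ for all $i$. In that case $|I|<|I'|$ or $I=I'$. So the matrix $A$ is triangular. Its diagonal entries are
\[
A_{I,I}=|\mathrm{Aut}(b_{n+1},\dots,b_{n+r})|\binom{-\chi-r}{D-|I|}\prod_{i=1}^{n+r}\omega_{b_i}(b_i)\neq0 .\qedhere
\]
\end{proof}

\section{Degrees below \texorpdfstring{$2g/3$}{2g/3}}\label{sec:low}

In this section we show that the constant $2/3$ in theorem~\ref{thm:main} cannot be lowered.

\begin{proposition}
If $n\geq1$ and $0\leq d\leq(2g-4)/3$, then the map~\eqref{eq:map} is not injective.
\end{proposition}

\begin{proof}
Put $k=g-1-d$, so that $3k-g-1\geq0$. For one of the values $j=1,2$, the sequence $(j,1,\dots,1)$ of length $n$ is admissible in degree $k$. The corresponding relation $\rho\in S_k$ is non-zero, since its coefficient of $\kappa_1^k$ is $(-5/36)^k/k!$. The element $\rho\,\psi_2\cdots\psi_n$ lies in the kernel of~\eqref{eq:map}.
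\end{proof}

For $n\geq1$, this leaves the bijectivity of~\eqref{eq:map} undecided only for $2g-3\leq3d\leq2g$. The perfect pairing conjectures ask only for surjectivity. The next proposition shows that the Faber-Zagier relations cannot give surjectivity with a smaller constant either.

\begin{proposition}
Let $n=0$, $\frac12<\gamma<\frac23$, and $d=\lfloor\gamma g\rfloor$. For large $g$, the quotient of $S_d$ by the relations of lemma~\ref{lem:rel} has dimension larger than $p(g-2-d)$.
\end{proposition}

\begin{proof}
Up to scalars, the relations are indexed by partitions of size at most $w$ whose parts $j_i-1$ are not congruent to $2$ modulo $3$. The allowed parts have density $2/3$. By~\cite{Erd42}, the number of relations is therefore at most $\exp\big((1+o(1))\pi\sqrt{4w/9}\big)$, while $\log p(d)\sim\pi\sqrt{2d/3}$. For $\gamma<\frac23$ we have $\frac49(3\gamma-1)<\frac23\gamma$, so the quotient has dimension $(1-o(1))\,p(d)$. Since $\gamma>\frac12$, this exceeds $p(g-2-d)$ for large $g$.
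\end{proof}

\begin{remark}
If the Faber-Zagier relations are complete, as conjectured in~\cite{PP}, it follows that Faber's pairing is not perfect in these degrees. We do not prove this unconditionally.
\end{remark}

\end{document}
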